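# Collapsing complex Monge–Ampère equations over compact Hermitian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a uniform $L^\infty$-estimate for complex Monge–Ampère equations on a compact Hermitian manifold collapsing onto the base of a holomorphic map, and we find the exact order of the normalizing constant. The fibres may have arbitrary singularities, the metrics satisfy no closedness condition, and the density lies in $L\log^{n+\varepsilon}L$. As an application, we show that if the canonical bundle is semiample of intermediate Kodaira dimension, then the normalized Chern–Ricci flow converges, from every initial metric, to a twisted Kähler–Einstein current on the canonical model.

**Contents.** 1. Introduction. 2. Subsolutions with the collapsing volume. 3. Uniform estimates for the solutions. 4. Convergence of the Chern–Ricci flow. 5. Appendix.

## 1. Introduction

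In 2010 Tosatti and Weinkove [TW1], completing work of Cherrier [Che], removed the Kähler hypothesis from Yau's theorem [Yau]. The price is an unknown constant in the equation. We write $dd^c=i\partial\bar\partial$.

**Theorem 1.1 (Tosatti–Weinkove).** *Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n$ and let $\Omega>0$ be a smooth volume form. There exist a unique constant $c>0$ and a smooth function $\varphi$, unique up to a constant, such that $\omega+dd^c\varphi>0$ and $(\omega+dd^c\varphi)^n=c\,\Omega$.*

We study this equation when the metric collapses. Throughout, $X,\omega,\Omega$ are as above, and $\pi:X\to Y$ is a surjective holomorphic map onto a compact reduced irreducible complex space of dimension $m$, with $0<m<n$. We fix a Hermitian form $\omega_Y$ on $Y$, that is, a form which is locally the restriction of a Hermitian form under an embedding in $\mathbb C^N$. We set

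$$r:=n-m,\qquad \chi:=\pi^*\omega_Y,\qquad \omega_t:=\chi+t\omega\quad(0<t\le1),$$

and for a Borel function $f\ge0$ and $\varepsilon>0$,

$$I_\varepsilon(f):=\int_X f\log^{n+\varepsilon}(e+f)\,\Omega .$$

When $\omega$ and $\omega_Y$ are Kähler, Tian conjectured that the solutions of $(\omega_t+dd^c\varphi)^n=c\,f\,\Omega$ are bounded uniformly in $t$ (see [KT]). This was proved by Demailly and Pali [DP] and by Eyssidieux, Guedj and Zeriahi [EGZ2]. It underlies the work of Song and Tian [ST1] on the collapsing Kähler–Ricci flow. Both proofs use the fact that the total Monge–Ampère mass is a cohomological quantity, of order $t^r$.

That fact fails for Hermitian metrics. The Hermitian estimates of [DK], [KN], [GL2] and the recent [DZZ] require a fixed metric, a non-collapsing hypothesis, or a lower bound on Monge–Ampère masses. To our knowledge, the following problem has remained open.

**Problem 1.2.** *Does Tian's conjecture hold for arbitrary Hermitian forms $\omega$ and $\omega_Y$? Is the constant $c$ still of order $t^r$?*

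We answer both questions affirmatively, for the same class of densities as in [DP].

**Theorem 1.3.** *For all $\varepsilon,K>0$ there is a constant $C$ with the following property. Let $t\in(0,1]$, let $f\ge0$ satisfy $\int_Xf\,\Omega=1$ and $I_\varepsilon(f)\le K$, let $c>0$, and let $\varphi$ be a bounded $\omega_t$-plurisubharmonic solution of*

$$(\omega_t+dd^c\varphi)^n=c\,f\,\Omega. \tag{1.1}$$

*Then:*

**(A)** $\;C^{-1}t^{r}\le c\le C\,t^{r}$.

**(B)** $\;\sup_X\varphi-\inf_X\varphi\le C$.

The theorem fails if $\chi$ is replaced by an arbitrary semipositive form (Appendix A).

Our application concerns the Chern–Ricci flow [TW2], [TW3]. Assume that $K_X$ is semiample, with Kodaira dimension $m$ and $0<m<n$. A suitable power $K_X^\ell$ defines a map $\pi:X\to Y\subset\mathbb P^N$ with connected fibres onto a normal variety. Take $\omega_Y=\ell^{-1}\omega_{FS}|_Y$, and choose $\Omega$ with $\operatorname{Ric}(\Omega)=-\chi$. The normalized flow

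$$\partial_s\,\omega(s)=-\operatorname{Ric}(\omega(s))-\omega(s),\qquad \omega(0)=\omega,$$

exists for all $s\ge0$ by [TW2]. It has the form $\omega(s)=\hat\omega_s+dd^c\varphi$, where $\hat\omega_s:=(1-e^{-s})\chi+e^{-s}\omega$ and

$$\dot\varphi=\log\frac{e^{rs}(\hat\omega_s+dd^c\varphi)^n}{\Omega}-\varphi,\qquad\varphi(0)=0. \tag{1.2}$$

Let $Y^\circ\subset Y_{\rm reg}$ be the Zariski open set of regular values of $\pi$, and put $X^\circ:=\pi^{-1}(Y^\circ)$. Theorem 1.1, applied on each fibre, gives a function $F>0$ on $Y^\circ$ and a function $\rho$ on $X^\circ$ such that $\omega+dd^c\rho$ is positive along the fibres and

$$\binom nm\,(F\circ\pi)\;\chi^m\wedge(\omega+dd^c\rho)^r=\Omega. \tag{1.3}$$

**Theorem 1.4.** *In this setting, the following statements hold for every initial Hermitian metric $\omega$.*

**(A)** *The functions $\varphi$ and $\dot\varphi$ are bounded on $X\times[0,\infty)$. In particular $C^{-1}e^{-rs}\Omega\le\omega(s)^n\le Ce^{-rs}\Omega$.*

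**(B)** *There is a unique bounded $\omega_Y$-plurisubharmonic function $u$ on $Y$ such that*

$$(\omega_Y+dd^cu)^m=e^uF\,\omega_Y^m\quad\text{on }Y^\circ. \tag{1.4}$$

*As $s\to\infty$, $\varphi$ converges to $u\circ\pi$ locally uniformly on $X^\circ$, and $\omega(s)$ converges to $\pi^*(\omega_Y+dd^cu)$ as currents on $X$.*

For Kähler $\omega$ this is the theorem of Song and Tian [ST1], [ST2]. The non-Kähler collapsing case was treated by Tosatti, Weinkove and Yang [TWY1] for elliptic bundles over curves, with Gauduchon initial metrics. Unlike in the Kähler case, the limit current depends on the initial metric (Remark 4.1). We do not prove convergence of the metric tensors, nor smoothness of $u$ on $Y^\circ$ in general.

The starting idea is that of Demailly and Pali. Once Monge–Ampère measures are divided by the collapsing volume, the uniform exponential integrability of potentials yields a volume–capacity inequality whose constants do not degenerate [DP, Lemma 2.9]. We apply this idea on the Kähler model $\mathbb P^m\times\mathbb P^r$, on the base and on the fibres simultaneously. It produces subsolutions whose oscillation along the fibres is at most $t$. Such functions can be cut off at a cost $O(t)$ in the fibre directions, which $\omega_t$ can absorb. We then transplant them to $X$ by generically finite local maps, so the singular fibres need no separate treatment.

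## 2. Subsolutions with the collapsing volume

Constants denoted by $C$ or $c_k$ may depend on the fixed geometric data and on $\varepsilon,K$. They never depend on $t$ or on the functions under consideration. We abbreviate plurisubharmonic to psh.

**Basic facts about Hermitian pluripotential theory.** Let $\gamma$ be a Hermitian form on a compact connected manifold of dimension $n$. Products of currents $\gamma+dd^cv$, with $v$ bounded and $\gamma$-psh, are defined by Bedford–Taylor theory and are positive [BT], [DK]. The maximum of two $\gamma$-psh functions is $\gamma$-psh. We use three further results.

**(F1)** *Exponential integrability* ([Hö], [Ti], [GL2]). There are $\alpha,C>0$, depending on $\gamma$, such that $\int e^{-\alpha(v-\sup v)}\gamma^n\le C$ for every $\gamma$-psh function $v$.

**(F2)** *Domination principle* ([GL1], [GL2]). Let $v,w$ be bounded and $\gamma$-psh. If $(\gamma+dd^cv)^n\le\theta\,(\gamma+dd^cw)^n$ on $\{v<w\}$ for some constant $\theta\in[0,1)$, then $v\ge w$.

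**(F3)** *Mixed inequality* ([Ng]). If $v$ is bounded and $\gamma$-psh and $(\gamma+dd^cv)^n\ge h\,\gamma^n$, then $(\gamma+dd^cv)\wedge\gamma^{n-1}\ge h^{1/n}\gamma^n$.

For $q,\delta>0$ we also have

$$ab^q\le C_{q,\delta}\left(a\log^q(e+a)+e^{\delta b}\right)\qquad(a,b\ge0), \tag{2.1}$$

as one sees by separating the cases $a\ge e^{\delta b/2}$ and $a<e^{\delta b/2}$.

The goal of this section is the following result.

**Theorem 2.1.** *For all $\varepsilon,K>0$ there is $c_0>0$ with the following property. For every $t\in(0,1]$ and every $g\ge0$ with $I_\varepsilon(g)\le K$, there is a continuous $\omega_t$-psh function $\Psi$ on $X$ such that*

$$-1\le\Psi\le0,\qquad(\omega_t+dd^c\Psi)^n\ge c_0\,t^r g\,\Omega .$$

We first work on $Z:=\mathbb P^m\times\mathbb P^r$, with points $(y,z)$. Let $\eta_1,\eta_2$ be the Fubini–Study forms of volume one on the two factors. Put $\eta_t:=\eta_1+t\eta_2$, and let $V$ be the probability measure $\eta_1^m\wedge\eta_2^r$.

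**Definition 2.2.** A *$t$-pair* $(\psi,u)$ consists of a continuous $\eta_t$-psh function $\psi$ on $Z$ and a continuous $\eta_1$-psh function $u$ on $\mathbb P^m$ such that

$$-1\le u\le0,\qquad u(y)-t\le\psi(y,z)\le u(y).$$

A countable convex combination of $t$-pairs converges uniformly, and is therefore a $t$-pair.

**Lemma 2.3.** *There are $\alpha,C_0>0$, depending only on $n$, with the following property. Let $t\in(0,1]$, let $A\ge1$, and let $g\ge0$ be a function on $Z$ with $\mu:=\int g\,dV\in(0,\infty)$. Then there exist a $t$-pair $(\psi,u)$ and a Borel set $S$ with $V(S)\le C_0e^{-\alpha A}$ such that*

$$(\eta_t+dd^c\psi)^n\ge\frac{t^r}{3\mu A^n}\,g\,dV\quad\text{on }Z\smallsetminus S.$$

*Proof.* Let $\alpha$ be an exponent in (F1) valid for both $(\mathbb P^m,\eta_1)$ and $(\mathbb P^r,\eta_2)$. Choose a smooth $h_0\ge0$ with $\int|h_0-g|\,dV\le\mu e^{-\alpha A}$, and put $h:=h_0+\mu$. Then $\int h\,dV\le3\mu$, and $S_0:=\{g>h\}$ has measure at most $e^{-\alpha A}$.

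Since $\int_Z\eta_t^n=\binom nm t^r$, Yau's theorem gives a smooth $\eta_t$-psh function $w$ with

$$\max_Zw=0,\qquad(\eta_t+dd^cw)^n\ge\frac{t^r}{3\mu}\,h\,dV .$$

Each function $w(\cdot,z)$ is $\eta_1$-psh. Hence $w^*(y):=\max_zw(y,z)$ is continuous and $\eta_1$-psh, with maximum $0$. For each $y$, the function $t^{-1}(w(y,\cdot)-w^*(y))$ is $\eta_2$-psh, with maximum $0$. By (F1) and Fubini's theorem, the closed set

$$S_1:=\{w^*\le-A\}\cup\{w\le w^*-At\}$$

has measure at most $Ce^{-\alpha A}$. Define

$$u:=\max\{w^*/A,\,-1\},\qquad\psi:=\max\{w/A,\;u-t\}.$$

Since $A\ge1$ and $w\le w^*$, this is a $t$-pair. On the open set $Z\smallsetminus S_1$ we have $\psi=w/A$, so $\eta_t+dd^c\psi\ge A^{-1}(\eta_t+dd^cw)$ there. We take $S:=S_0\cup S_1$. $\square$

The next step removes the exceptional set.

**Lemma 2.4.** *Let $g\ge0$ satisfy $\int_Zg\log^{n+\varepsilon}(e+g)\,dV\le K$. For every $t\in(0,1]$ there is a $t$-pair $(\psi,u)$ with*

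$$(\eta_t+dd^c\psi)^n\ge c_1t^rg\,dV\quad\text{on }Z,$$

*where $c_1=c_1(n,\varepsilon,K)>0$.*

*Proof.* For $j\ge0$ put $\Lambda_j:=\exp(2^j)$ and $A_j:=2^j\max\{1,2/\alpha\}$. Let

$$E_0:=\{g\le\Lambda_0\},\qquad E_{j+1}:=\{\Lambda_j<g\le\Lambda_{j+1}\}.$$

We construct sets $D_j\subset\{g\le\Lambda_j\}$ inductively, starting with $D_0:=E_0$. Given $D_j$, put $\mu_j:=\int_{D_j}g\,dV$. Lemma 2.3, applied to $g\mathbf 1_{D_j}$ and $A_j$, gives a $t$-pair $(\psi_j,u_j)$ and a set $S_j$. If $\mu_j=0$, we take the zero pair and $S_j=\emptyset$. Then we set

$$D_{j+1}:=E_{j+1}\cup(D_j\cap S_j).$$

Thus the part of the density missed at one step is passed on to the next.

We have $\mu_0\le e$ and

$$\mu_{j+1}\le K\,2^{-j(n+\varepsilon)}+\Lambda_jC_0e^{-\alpha A_j}\le K\,2^{-j(n+\varepsilon)}+C_0\exp(-2^j).$$

Consequently $\mu_jA_j^n\le C\,2^{-j\varepsilon}$, and

$$(\eta_t+dd^c\psi_j)^n\ge C^{-1}2^{j\varepsilon}\,t^rg\,dV\quad\text{on }D_j\smallsetminus S_j. \tag{2.2}$$

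A point of $E_k$ that lies in none of the sets $D_j\smallsetminus S_j$ belongs to $S_j$ for all $j\ge k$. Since $V(S_j)\to0$, the sets $D_j\smallsetminus S_j$ cover $Z$ up to a null set.

Let $b_j:=(1-2^{-\varepsilon/n})\,2^{-j\varepsilon/n}$, so that $\sum b_j=1$, and put $(\psi,u):=\sum b_j(\psi_j,u_j)$. By positivity of mixed products,

$$(\eta_t+dd^c\psi)^n\ge b_j^n(\eta_t+dd^c\psi_j)^n\quad\text{for every }j.$$

Together with (2.2), this proves the lemma. $\square$

**Proof of Theorem 2.1.**

*Step 1: local maps to the model.* Fix $x_0\in X$. Embed a neighbourhood $W$ of $\pi(x_0)$ as a closed analytic subset of a ball in $\mathbb C^N$. Let $\zeta$ be a smooth function with compact support in this ball, with $0\le\zeta\le1$ and $\zeta=1$ near $\pi(x_0)$.

Choose concentric coordinate balls $B'\Subset B$ centred at $x_0$, relatively compact in a chart, such that $\overline B\subset\pi^{-1}(W)$ and $\zeta\circ\pi=1$ on $B$. Let $\xi\in C_c^\infty(B)$ satisfy $0\le\xi\le1$ and $\xi=1$ on $B'$.

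The map $\pi$ has generic rank $m$. We can therefore select $m$ coordinates $p=(p_1,\dots,p_m)$ of $\mathbb C^N$ and $r$ coordinates $q=(q_1,\dots,q_r)$ of the chart such that the Jacobian $J$ of

$$P:=(p\circ\pi,\;q):B\longrightarrow\mathbb C^m\times\mathbb C^r\subset Z$$

is not identically zero. Write $P^*dV=\sigma\,\Omega$. The function $\sigma$ is comparable to $|J|^2$, so $\sigma^{-\delta}$ is integrable on $B'$ for some $\delta>0$. Moreover

$$P^*\eta_t=(p\circ\pi)^*\eta_1+t\,q^*\eta_2\le C\omega_t\quad\text{on }B. \tag{2.3}$$

None of these choices depends on $t$ or $g$.

*Step 2: transfer of the density.* For $w\in Z$ put

$$\tilde g(w):=\sup\{\,g(x)/\sigma(x)\;:\;x\in B',\ J(x)\ne0,\ P(x)=w\,\},$$

with $\sup\emptyset=0$. This is a Borel function, because $B'\smallsetminus\{J=0\}$ is a countable union of open sets on which $P$ is injective. Bounding a supremum by a sum and changing variables, we obtain

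$$\int_Z\tilde g\log^{n+\varepsilon}(e+\tilde g)\,dV\le\int_{B'}g\log^{n+\varepsilon}(e+g/\sigma)\,\Omega .$$

Now $\log(e+g/\sigma)\le\log(e+g)+\log(1+1/\sigma)$. By (2.1), the last integral is at most

$$C\,I_\varepsilon(g)+C\int_{B'}(1+1/\sigma)^\delta\,\Omega\le C.$$

Lemma 2.4 gives a $t$-pair $(\psi,u)$ for $\tilde g$. Since $P$ is a local biholomorphism outside $\{J=0\}$ and $(\tilde g\circ P)\,\sigma\ge g$ on $B'\smallsetminus\{J=0\}$, we get

$$\big(P^*\eta_t+dd^c(\psi\circ P)\big)^n\ge c_2t^rg\,\Omega\quad\text{on }B'. \tag{2.4}$$

*Step 3: cutting off along the fibres.* The function $U:=u\circ p\circ\pi$ is defined on all of $\pi^{-1}(W)$, and $U-t\le\psi\circ P\le U$ on $B$. Put

$$\Phi_0:=\begin{cases}\max\{U,\;\psi\circ P+t(3\xi-1)\}&\text{on }B,\\ U&\text{on }\pi^{-1}(W)\smallsetminus B.\end{cases}$$

Where $\xi=0$ the maximum equals $U$, so the two definitions agree near $\partial B$. On $B'$ we have $\Phi_0=\psi\circ P+2t$. Also $-1\le\Phi_0\le2$.

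On compact subsets of $\pi^{-1}(W)$ we have $dd^cU\ge-C\chi$. In addition $t\,dd^c\xi\ge-Ct\omega$. With (2.3), this gives $dd^c\Phi_0\ge-C\omega_t$ near $\pi^{-1}(\operatorname{supp}\zeta)$.

*Step 4: cutting off along the base.* Put

$$\Phi:=\max\{\Phi_0+5\,\zeta\circ\pi-3,\;0\}\quad\text{on }\pi^{-1}(W).$$

This function vanishes wherever $\zeta\circ\pi=0$, so it extends by zero to a continuous function on $X$. It satisfies $0\le\Phi\le4$, and $\Phi=\psi\circ P+2t+2$ on $B'$.

We have $dd^c(\zeta\circ\pi)\ge-C\chi$. Hence there is $M\ge4$, independent of $t$ and $g$, such that $M\omega_t+dd^c\Phi\ge0$ on $X$ and $M\omega_t\ge P^*\eta_t$ on $B'$. By (2.4),

$$\big(\omega_t+dd^c(\Phi/M)\big)^n\ge M^{-n}c_2\,t^rg\,\Omega\quad\text{on }B'.$$

Finally, cover $X$ by finitely many balls $B'$. Let $\Psi+1$ be the average of the corresponding functions $\Phi/M$. Positivity of mixed products gives the required inequality on each ball. $\square$

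## 3. Uniform estimates for the solutions

Let $t,f,c,\varphi$ be as in Theorem 1.3. We define $Y^\circ$ and $X^\circ$ as in the introduction. The set $X\smallsetminus X^\circ$ is a proper analytic subset of $X$.

**Lemma 3.1.** *For every compact set $L\subset X^\circ$ there is a constant $C_L$ such that*

$$\int_L(\omega_t+dd^c\varphi)\wedge\omega_t^{n-1}\le C_L\,t^r .$$

*Proof.* Write $\Theta:=\omega_t+dd^c\varphi\ge0$. By Gauduchon's theorem [Gau], there is a smooth function $G_X>0$ with $dd^c(G_X\omega^{n-1})=0$. Stokes' formula gives

$$\int_X\Theta\wedge\omega^{n-1}\le C\int_X\omega_t\wedge G_X\omega^{n-1}\le C. \tag{3.1}$$

Apply the same theorem on each connected component of each fibre over $Y^\circ$. The kernel of $G\mapsto dd^c(G\omega^{r-1})$ on that component is spanned by a positive function $G$ (a constant if $r=1$), which we normalize by $\int G\,\omega^r=1$. These are kernels of constant dimension of a smooth family of elliptic operators, so $G$ is smooth on $X^\circ$.

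Choose $\zeta\in C_c^\infty(Y^\circ)$ with $\zeta\ge0$ and $\zeta=1$ on $\pi(L)$, and put

$$T:=\pi^*(\zeta\,\omega_Y^m)\wedge G\,\omega^{r-1}.$$

The form $\zeta\omega_Y^m$ has top degree on $Y^\circ$. Its pull-back is therefore closed, and the product of this pull-back with another form depends only on the restriction of that form to the fibres. It follows that $dd^cT=0$ and $\chi\wedge T=0$. Thus

$$\int_L\Theta\wedge\chi^m\wedge\omega^{r-1}\le C_L\int_X\Theta\wedge T=C_L\,t\int_X\omega\wedge T. \tag{3.2}$$

Since $\chi^{m+1}=0$ and $\chi\le C\omega$, the binomial formula gives

$$\omega_t^{n-1}\le C\left(t^{r-1}\chi^m\wedge\omega^{r-1}+t^r\omega^{n-1}\right).$$

The lemma now follows from (3.1) and (3.2). $\square$

**Proof of Theorem 1.3, part A.** Let $\Psi$ be given by Theorem 2.1 for $g=f$. If $c<c_0t^r$, then (F2) applies to $\varphi$ and $\Psi+a$ for every $a\in\mathbb R$. This gives $\varphi\ge\Psi+a$ for all $a$, which is absurd. Hence $c\ge c_0t^r$.

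For the upper bound, choose $R=R(n,\varepsilon,K)$ so large that $\int_{\{f>R\}}f\,\Omega\le1/4$. Choose a compact set $L\subset X^\circ$ with $\int_{X\smallsetminus L}\Omega\le1/(4R)$. Then $\int_{L\cap\{f\le R\}}f\,\Omega\ge1/2$, so

$$\int_Lf^{1/n}\,\Omega\ge\tfrac12R^{1/n-1}.$$

On $L$ we have $\omega_t^n\ge t^r\chi^m\wedge\omega^r\ge C^{-1}t^r\Omega$. By (F3) and Lemma 3.1,

$$C^{-1}c^{1/n}\,t^{r-r/n}\int_Lf^{1/n}\,\Omega\le\int_L(\omega_t+dd^c\varphi)\wedge\omega_t^{n-1}\le C\,t^r.$$

Therefore $c\le C_1t^r$ for a uniform constant $C_1$. $\square$

**Proof of part B.** Normalize $\sup_X\varphi=0$. Since $\omega_t\le C\omega$, fact (F1) gives $\int_Xe^{-\alpha\varphi}\Omega\le C$, with $\alpha$ and $C$ independent of $t$. Put

$$\delta:=\varepsilon/2,\qquad g:=(1-\varphi)^\delta f.$$

We have $\log(e+g)\le\log(e+f)+\delta(1-\varphi)$, and hence

$$g\log^{n+\delta}(e+g)\le Cf\left(\log^{n+\varepsilon}(e+f)+(1-\varphi)^{n+\varepsilon}\right).$$

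By (2.1), $I_\delta(g)$ is uniformly bounded. Theorem 2.1 provides an $\omega_t$-psh function $\Psi$ with $-1\le\Psi\le0$ and

$$(\omega_t+dd^c\Psi)^n\ge c_3\,t^r(1-\varphi)^\delta f\,\Omega .$$

Fix $a>0$ with $c_3(1+a)^\delta\ge2C_1$. On $\{\varphi<\Psi-a\}$ we have $1-\varphi>1+a$. Part A then gives, on this set,

$$(\omega_t+dd^c\varphi)^n\le C_1t^rf\,\Omega\le\tfrac12(\omega_t+dd^c\Psi)^n.$$

By (F2), $\varphi\ge\Psi-a\ge-1-a$ on $X$. $\square$

## 4. Convergence of the Chern–Ricci flow

We now work in the setting of Theorem 1.4, and $\varphi$ denotes the solution of (1.2). Traces are taken with respect to $\omega(s)$, and $\Delta:=\operatorname{tr}dd^c$.

**Proof of Theorem 1.4, part A.** Since $\hat\omega_s^n\le Ce^{-rs}\Omega$, the maximum principle gives $\varphi\le C$. For the remaining bounds it suffices to consider $s\ge1$.

By Theorems 1.1 and 1.3, for each integer $k\ge0$ there is a smooth function $\psi_k$ such that

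$$|\psi_k|\le C,\qquad\omega_{e^{-k}}+dd^c\psi_k>0,\qquad(\omega_{e^{-k}}+dd^c\psi_k)^n\ge C^{-1}e^{-rk}\Omega .$$

Let $\theta\ge0$ be smooth and supported in $(-1,1)$, with $\sum_{k\in\mathbb Z}\theta(s-k)=1$. Put

$$w:=\tfrac13\sum_k\theta(s-k)\,\psi_k\qquad(s\ge1).$$

If $s\ge1$ and $|s-k|\le1$, then $\hat\omega_s\ge\frac13\omega_{e^{-k}}$. For each $s$, one of the weights is at least $1/2$. Therefore

$$|w|+|\dot w|\le C,\qquad\hat\omega_s+dd^cw>0,\qquad(\hat\omega_s+dd^cw)^n\ge C^{-1}e^{-rs}\Omega. \tag{4.1}$$

At a minimum of $\varphi-w$ on $X\times[1,s_1]$ with $s>1$, we have $\dot\varphi\le\dot w$ and $\omega(s)\ge\hat\omega_s+dd^cw$. Equations (1.2) and (4.1) give $\varphi\ge-C$ at that point. Hence $\varphi$ is bounded.

Put $H:=\dot\varphi+\varphi=\log(e^{rs}\omega(s)^n/\Omega)$. Differentiating the flow gives

$$(\partial_s-\Delta)H=\operatorname{tr}\chi-m,\qquad(\partial_s-\Delta)\varphi=\dot\varphi-n+\operatorname{tr}\hat\omega_s .$$

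It follows that

$$(\partial_s-\Delta)\big((e^s-1)\dot\varphi-\varphi\big)=re^s+m-\operatorname{tr}\omega\le re^s+m.$$

Thus $(e^s-1)\dot\varphi-\varphi\le r(e^s-1)+ms$, and $\dot\varphi\le C$ for $s\ge1$.

Finally, (4.1) and the arithmetic–geometric mean inequality give

$$(\partial_s-\Delta)(H+\varphi-w)\ge H-C+\operatorname{tr}(\hat\omega_s+dd^cw)\ge H-C+C^{-1}e^{-H/n}.$$

At a minimum of $H+\varphi-w$ on $X\times[1,s_1]$ with $s>1$, the last expression is nonpositive, which forces $H\ge-C$. So $H$ and $\dot\varphi$ are bounded below. $\square$

**Proof of part B.**

*Step 1: the fibrewise data.* Normalize $\rho$ in (1.3) to have mean zero on each fibre, with respect to $\omega^r$. The linearization of the fibrewise equation is $(h,b)\mapsto\Delta_{\rm fibre}h+b$, with $h$ of mean zero and $b\in\mathbb R$. This is an isomorphism between the usual Hölder spaces. By the implicit function theorem and uniqueness, $\rho$ and $F$ are smooth.

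At a maximum of $\rho$ on a fibre, (1.3) gives $\Omega\le\binom nmF\,\chi^m\wedge\omega^r\le CF\,\Omega$. Hence $F\ge F_0$ on $Y^\circ$ for a constant $F_0>0$.

For a smooth positive $(1,1)$-form $\gamma$ on $Y^\circ$, put

$$\Gamma_s(\gamma):=\pi^*\gamma+e^{-s}(\omega-\chi+dd^c\rho).$$

The form in parentheses is positive along the fibres. On any compact subset of $X^\circ$, the form $\Gamma_s(\gamma)$ is therefore positive for large $s$. By (1.3), uniformly on that subset,

$$\frac{e^{rs}\,\Gamma_s(\gamma)^n}{\Omega}\longrightarrow\frac{\gamma^m}{F\,\omega_Y^m}\qquad(s\to\infty). \tag{4.2}$$

From now on we identify functions on $Y$ with their pull-backs to $X$.

*Step 2: approximate equations on the base.* Choose an increasing sequence $\zeta_j\in C_c^\infty(Y^\circ)$ with $0\le\zeta_j\le1$, such that $\zeta_j=1$ on any given compact set for large $j$. Put $F_j:=\zeta_jF+(1-\zeta_j)F_0$. These functions are smooth on $Y$, and they increase to $F$ on $Y^\circ$.

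Apply [DP, Theorem 6.1] or [EGZ1] on a resolution of $Y$; if $m=1$, the result is classical. We obtain a bounded $\omega_Y$-psh function $u_j$, smooth on $Y_{\rm reg}$, such that $\gamma_j:=\omega_Y+dd^cu_j$ satisfies

$$\gamma_j^m=e^{u_j}F_j\,\omega_Y^m.$$

In particular $\gamma_j>0$ on $Y^\circ$. By the comparison principle, $u_{j+1}\le u_j\le-\log F_0$. Put

$$N:=\sup_{X\times[0,\infty)}|\varphi|,\qquad N_j:=\sup_{Y^\circ}|u_j|.$$

Since $Y\smallsetminus Y^\circ$ is algebraic, there is a smooth function $v\le0$ on $Y^\circ$ with $\omega_Y+dd^cv\ge0$ that tends to $-\infty$ at $Y\smallsetminus Y^\circ$. The sets $L_R:=\pi^{-1}\{v\ge-R\}$ are compact and exhaust $X^\circ$. Fix a compact set $L\subset X^\circ$ and $\delta\in(0,1/2)$.

*Step 3: the upper barrier.* Fix $j$. Choose $R$ such that $L\subset L_R$ and $\delta R\ge N+2N_j+1$. On $L_R$ consider

$$Q:=\varphi-(1+\delta)u_j+\delta v-e^{-s}\rho .$$

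For large $s$, we have $Q\le0$ on $\{v=-R\}$. At a spatial maximum of $Q$ in $\{v>-R\}$ we have $\omega(s)\le\Gamma_s((1+\delta)\gamma_j)$. Since $F_j\le F$, equations (1.2) and (4.2) give at such a point

$$\partial_sQ\le u_j+m\delta-\varphi+o(1)\le-Q+\delta(N_j+m)+o(1).$$

Here $o(1)$ tends to zero uniformly on $L_R$ as $s\to\infty$.

Let $\beta:=\delta(N_j+m+1)$. The maximum principle, applied to $e^s(Q-\beta)$ from a large initial time, shows that $\limsup_{s\to\infty}\max_{L_R}Q\le\beta$. Letting $\delta\to0$, we obtain

$$\limsup_{s\to\infty}\,\max_L(\varphi-u_j)\le0. \tag{4.3}$$

As $L$ is arbitrary, it follows that $u_j\ge-N$ on $Y^\circ$. Thus $N_j\le N':=\max\{N,|\log F_0|\}$ for all $j$, and $u_j$ decreases to a bounded $\omega_Y$-psh function $u$.

By Bedford–Taylor convergence, $u$ solves (1.4). Monge–Ampère measures of bounded potentials do not charge proper analytic sets. Uniqueness therefore follows from [DP, Theorem 4.2 (B)], applied on a resolution of $Y$.

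*Step 4: the lower barrier.* Now choose $R$, independently of $j$, such that $L\subset L_R$ and $\delta R\ge N+N'+1$. Take any $j$ so large that $F_j=F$ on $L_R$, and consider

$$Q:=(1-\delta)u_j+\delta v+e^{-s}\rho-\varphi .$$

Again $Q\le0$ on $\{v=-R\}$ for large $s$. At a spatial maximum in $\{v>-R\}$, for large $s$, we have $\omega(s)\ge\Gamma_s((1-\delta)\gamma_j)>0$. Since $\log(1-\delta)\ge-2\delta$, we get at such a point

$$\partial_sQ\le\varphi-u_j+2m\delta+o(1)\le-Q+\delta(N'+2m)+o(1).$$

The same maximum principle gives, for all sufficiently large $j$,

$$\limsup_{s\to\infty}\,\max_L(u_j-\varphi)\le\delta\big(2N'+2m+1+\max_L|v|\big).$$

Since $\delta$ is arbitrary, this and (4.3) imply

$$\lim_{j\to\infty}\;\limsup_{s\to\infty}\,\max_L|\varphi-u_j|=0.$$

Hence $(u_j)$ is uniformly Cauchy on $L$, and $\varphi\to u$ uniformly on $L$. By part A the convergence also holds in $L^1(X)$, which gives the convergence of the currents. $\square$

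**Remark 4.1.** Let $\mathcal V(y):=\int_{\pi^{-1}(y)}(\omega+dd^c\rho)^r$ be the volume of the Chern–Ricci-flat metric on the fibre. Integrating (1.3) along the fibres gives $\binom nm\mathcal VF\omega_Y^m=\pi_*\Omega$. Thus $\omega_\infty:=\omega_Y+dd^cu$ satisfies, in the sense of currents on $Y^\circ$,

$$\operatorname{Ric}(\omega_\infty)=-\omega_\infty+\omega_{WP}+dd^c\log\mathcal V,\qquad\omega_{WP}:=\omega_Y+\operatorname{Ric}(\pi_*\Omega).$$

If $\omega$ is Kähler, then $\mathcal V$ is constant and this is the equation of Song and Tian, with $\omega_{WP}$ the Weil–Petersson form. In general, replacing $\omega$ by $e^{h\circ\pi}\omega$ multiplies $\mathcal V$ by $e^{rh}$. The limit therefore changes whenever $h$ is smooth and nonconstant.

## 5. Appendix

**Appendix A. Semipositivity alone is not sufficient.** On $\mathbb P^1\times\mathbb P^1$ take

$$\omega=\eta_1+\eta_2,\qquad\vartheta=\eta_1+h\,\eta_2,\qquad h(y)=\frac{|y|^2}{1+|y|^2}.$$

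The form $\vartheta$ is semipositive but not closed. The equation $(\vartheta+t\omega+dd^c\varphi_t)^2=c_t\,\omega^2$ is solved by a function of $y$ alone, determined by

$$(1+t)\eta_1+dd^c\varphi_t=\frac{c_t}{h+t}\,\eta_1 .$$

Since $\int_{\mathbb P^1}h^{-1}\eta_1=\infty$, we have $c_t\to0$, and the right-hand side tends to the Dirac mass at $y=0$. The oscillation of $\varphi_t$ therefore tends to infinity, although the density is constant and $\omega$ is Kähler.

**Appendix B. Relation with other works.** The capacity method and the Orlicz conditions on the density go back to Kołodziej [Ko]. Its collapsing version is due to [DP] and [EGZ2], after a special case in [KT]. A PDE proof in the Kähler setting was given by Guo, Phong and Tong [GPT].

In the Hermitian setting, Guedj and Lu [GL2] obtain estimates in two situations. In the first, the reference form dominates a fixed big form, which is impossible for the family $\omega_t$. In the second, the Monge–Ampère masses are bounded below. This covers collapsing when the mass is independent of the potential, for instance if $d\omega_Y=0$, $dd^c\omega=0$ and $d\omega\wedge d^c\omega=0$. The Orlicz estimates of Dang, Zhang and Zhou [DZZ] concern Hermitian metrics, big forms, and uniformly non-collapsing semipositive forms. Applying a fixed-metric subsolution to $t\omega\le\omega_t$ gives only $t^n$ in place of $t^r$ in Theorem 2.1.

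Two devices used above are taken from [GL2]: gluing local subsolutions, and inserting a weight depending on $\varphi$ into the density, as in the proof of Theorem 1.3 (B). The additional ingredients here are the subsolutions of Lemma 2.4, whose fibre oscillation is at most $t$, and their transplantation to $X$ in two stages.

For the Chern–Ricci flow, the extreme cases $m=0$ and $m=n$ were studied by Gill [Gi1], [Gi2]. On the elliptic bundles considered in [TWY1], that paper proves convergence of the metrics themselves, which is stronger than our conclusion. Theorem 1.4 allows every dimension, singular fibres and arbitrary initial metrics. In Section 4, the interpolation in time and the bounds on $\dot\varphi$ follow [ST1], [ST2]. The barriers adapt those of [ST1], [TWY2], which rest on Tsuji's use of a potential with logarithmic poles. The approximation by $F_j$ replaces the information about $F$ near the singular fibres that fibre integration provides in the Kähler case.
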